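\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bL{\mathbb{L}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cX{\mathcal{X}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Maximal regularity for nonlinear diffusion]
{Maximal $L_q(L_p)$-regularity for nonlinear diffusion equations with space-time nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
$$
\partial_t^\alpha u+Au\ni f,\quad t>0\,;\quad u(0)=0,
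$$
where $\alpha\in(0,1]$ and $A$ is a nonlinear diffusion operator, local or nonlocal, subject to no ellipticity, growth, scaling or smoothness condition. We prove
$$
\|\partial_t^\alpha u\|_{L_q((0,T);L_p)}+\|Au\|_{L_q((0,T);L_p)}\le N(\alpha,p,q)\|f\|_{L_q((0,T);L_p)}
$$
in two cases. For $\alpha=1$, the operator $A$ is the subdifferential of any nonlinear Dirichlet form and $p,q\in(1,\infty)$ are arbitrary. For $\alpha<1$, it is any $m$-completely accretive operator, $p\in(1,2]$ and $q\in(1,\infty)$. We also prove a weak type $(1,1)$ estimate, identify the optimal class of initial data when $\alpha q>1$, and show that the estimate is false for $\alpha<1$ and $p>(3-\alpha)/(1-\alpha)$. The results cover the $m$-Laplacian, its fractional versions and the total variation flow on arbitrary open sets.

The proofs use neither a fundamental solution nor duality. They rest on a rising sun inequality, an obstacle decomposition and a BMO estimate in time.
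\end{abstract}

\maketitle

\section{Introduction}

Equations with memory or with long jumps are standard models of anomalous transport. A Caputo derivative $\partial_t^\alpha$ of order $\alpha<1$ accounts for the trapping of particles, and an integro-differential operator in space accounts for their jumps (see \cite{MK}). In non-Newtonian filtration, plasticity and image processing, the flux is moreover a nonlinear function of the gradient or of the increments of the unknown, and it may degenerate or saturate.

The subject of this article is the equation
\begin{equation}\label{main}
\partial_t^\alpha u+Au\ni f,\quad 0<t<T\,;\quad u(0)=u_0,
\end{equation}
where $\alpha\in(0,1]$ and $A$ is a nonlinear, possibly multivalued, diffusion operator. Typical choices, with $1<m<\infty$, are
\begin{equation}\label{typical}
-\operatorname{div}(|\nabla u|^{m-2}\nabla u),\qquad
\mathrm{p.v.}\int |u(x)-u(y)|^{m-2}(u(x)-u(y))\,k(x,y)\,dy,
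\end{equation}
where $k\ge0$ is a symmetric measurable kernel.

Kim, Park and Ryu \cite{KPR} treated $\alpha<1$ and the linear operator $A=\phi(-\Delta)$, where $\phi$ is a Bernstein function with a lower scaling property. For $u_0=0$ and $p,q>1$ they proved
\begin{equation}\label{MR}
\|\partial_t^\alpha u\|_{L_q((0,T);L_p)}+\|Au\|_{L_q((0,T);L_p)}\le N\|f\|_{L_q((0,T);L_p)}
\end{equation}
by estimating the derivatives of the fundamental solution. The inequality \eqref{MR} makes sense for any $A$, and one may ask which property of a diffusion is responsible for it.

Our purpose is to show that \eqref{MR} does not depend on linearity. The relevant property is that the resolvents of $A$ preserve order and are nonexpansive in $L_1$ and $L_\infty$. Under this hypothesis we prove the following.
\begin{enumerate}
\item If $\alpha=1$ and $A$ is a subdifferential, then \eqref{MR} holds for all $p,q\in(1,\infty)$.
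\item If $\alpha<1$, then \eqref{MR} holds for $p\in(1,2]$ and all $q\in(1,\infty)$.
\item If $\alpha<1$ and $p=q>(3-\alpha)/(1-\alpha)$, then \eqref{MR} can fail, even for subdifferentials.
\end{enumerate}
The constant in (1) and (2) depends only on $\alpha,p,q$. For instance, the solution of
$$
u_t=\operatorname{div}(|\nabla u|^{m-2}\nabla u)+f,\qquad u(0)=0,
$$
with zero Dirichlet or Neumann data on any open set satisfies
$$
\|u_t\|_{L_q(L_p)}\le N(p,q)\|f\|_{L_q(L_p)},\qquad 1<p,q<\infty,
$$
uniformly in $m$, the dimension and the set. Statement (3) has no counterpart for linear diffusions. We do not settle the range $2<p\le(3-\alpha)/(1-\alpha)$ for $\alpha<1$.

The main new step in (1) is a level set inequality. Formally it reads
\begin{equation}\label{formal}
\iint_{O_\lambda}(u_t-\lambda)^2\le\iint_{O_\lambda}f^2,\qquad
O_\lambda=\Big\{(t,x):\sup_{h>0}\frac{u(t+h,x)-u(t,x)}h>\lambda\Big\},
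\end{equation}
and integration in $\lambda$ gives \eqref{MR} for $p=q>2$. To obtain \eqref{formal} we test the equation with $(u_t-\lambda)1_{O_\lambda}$. After discretization in time, this test function arises from one pass of bubble sort applied to $t\mapsto u(t,x)-\lambda t$ at each point $x$, and sorting cannot increase the energy. For $p<2$ we use an obstacle decomposition. The range $q>p$ comes from a reverse H\"older inequality with constant close to one if $\alpha=1$, and from a BMO estimate if $\alpha<1$.

We now describe earlier work. For linear symmetric Markov generators and $\alpha=1$, \eqref{MR} is a theorem of Lamberton \cite{La}; see \cite{We} for an extension and \cite{EGH} for a recent quantitative version. Thus (1) is a nonlinear Lamberton theorem. Linear equations with memory, rough coefficients or general L\'evy measures are studied in \cite{Za,DK,DL,DR}. For nonlinear $A$ of this generality, \eqref{MR} has been a Hilbert space result: the case $p=q=2$ is due to Brezis \cite{Br} for $\alpha=1$ and to Akagi \cite{Ak} for $\alpha<1$, both for subdifferentials. Cianchi and Maz'ya \cite{CM} refined the $L_2$ estimate for the $m$-Laplacian. In other norms, the results we know assume that $f$ is regular in time \cite{Ba,Gr}, that $A$ is homogeneous and $f=0$ \cite{BC}, or that the principal part is linear, as in \cite{BS}. The nonlinear Calder\'on--Zygmund theory of \cite{AM} estimates $\nabla u$, which is of lower order. We are not aware of an earlier proof of \eqref{MR} for $p\ne2$, even for the parabolic $m$-Laplace equation.

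Several tools are borrowed. Lemma \ref{decomp} is a nonlinear form of the filling scheme \cite{CO}, also known as partial balayage. The idea of using it in place of the Calder\'on--Zygmund decomposition is due to Ouyang, Spector and Stockdale \cite{OSS}, who applied it to the Riesz transforms; see also \cite{He} for linear semigroups. The sets in \eqref{formal} are those of F.~Riesz's rising sun lemma. Lemma \ref{holder} is in the spirit of \cite{IL}, and the passage to $q>p$ for $\alpha=1$ follows Gehring \cite{Ge}.

Section 2 contains the assumptions and the main results. In Section 3 we introduce a discrete equation and prove the decomposition. The key estimates are in Section 4. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6.

Throughout, $(\Omega,\mu)$ is a $\sigma$-finite measure space, functions are real-valued, $L_p=L_p(\Omega)$ has the norm $\|\cdot\|_p$, and $\langle\cdot,\cdot\rangle$ is the duality pairing. We put $\bL_{q,p}(T)=L_q((0,T);L_p)$, $p'=p/(p-1)$, $a_+=\max(a,0)$ and $a\wedge b=\min(a,b)$. The measure of a set $E$ is $|E|$. The constant $N$ may change from line to line and depends only on $\alpha,p,q$ unless more is indicated. We write $a\sim b$ if $a\le Nb$ and $b\le Na$.

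\section{Main results}

For $\alpha\in(0,1]$ let
$$
I^\alpha z(t)=\frac1{\Gamma(\alpha)}\int_0^t(t-s)^{\alpha-1}z(s)\,ds .
$$
If $u=u_0+I^\alpha z$, then $z$ is the Caputo derivative $\partial_t^\alpha u$, which is the usual derivative when $\alpha=1$.

A map $J:L_2\to L_2$ is a \emph{complete contraction} if
\begin{equation}\label{cc}
\int_\Omega\Phi(Ju-Jv)\,d\mu\le\int_\Omega\Phi(u-v)\,d\mu,\qquad u,v\in L_2,
\end{equation}
for every convex lower semicontinuous $\Phi:\bR\to[0,\infty]$ with $\Phi(0)=0$. Equivalently, $J$ preserves order and is nonexpansive for the norms of $L_1$ and $L_\infty$ (see \cite{BC}). We only use two consequences of \eqref{cc}: $J$ is nonexpansive for every $L_r$-norm, and
\begin{equation}\label{order}
u\le v+\lambda\quad\Longrightarrow\quad Ju\le Jv+\lambda\qquad\text{for constants }\lambda\ge0 .
\end{equation}

\begin{assumption}\label{ass}
(i) $A$ is a maximal monotone operator in $L_2$, $0\in A0$, and the resolvents $J_\ep=(I+\ep A)^{-1}$, $\ep>0$, are complete contractions.

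(ii) If $\alpha=1$, then $A=\partial\varphi$ for a convex lower semicontinuous $\varphi:L_2\to[0,\infty]$ with $\varphi(0)=0$.
\end{assumption}

Operators satisfying (i) are called $m$-completely accretive \cite{BC}. Functionals $\varphi$ satisfying (i) and (ii) are the nonlinear Dirichlet forms of \cite{CG}. Some condition like (ii) is needed for $\alpha=1$, since $A=\partial_x$ on $\bR$ satisfies (i).

By \cite[Lemma 7.1]{BC}, $\partial\varphi$ satisfies (i) if
\begin{equation}\label{twopoint}
\varphi(u+\beta(v-u))+\varphi(v-\beta(v-u))\le\varphi(u)+\varphi(v)
\end{equation}
for all smooth $\beta$ with $\beta(0)=0$ and $0\le\beta'\le1$. By convexity, \eqref{twopoint} holds for
\begin{equation}\label{forms}
\varphi(u)=\int\Psi(x,\nabla u)\,dx+\iint\psi(x,y,u(x)-u(y))\,dx\,dy+\int G(x,u)\,dx
\end{equation}
whenever the integrands are nonnegative, convex in the last variable and vanish when it is zero. This gives the following examples on arbitrary open sets.
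\begin{enumerate}
\item The operators \eqref{typical} and their sums, with Dirichlet or Neumann conditions.
\item The total variation flow, where $\varphi(u)=\int|Du|$.
\item Obstacle problems, where $G$ takes the value $\infty$.
\item The operator $\phi(-\Delta)$ for every Bernstein function $\phi$.
\end{enumerate}
For $\alpha<1$, non-variational operators such as $-\operatorname{div}a(x,\nabla u)$ with monotone $a$ are admissible too, provided they are maximal monotone and $0\in A0$.

Let $1<p<\infty$. Each $J_\ep$ extends from $L_2\cap L_p$ to a nonexpansive map of $L_p$. The extensions satisfy the resolvent identity, so they are the resolvents of an $m$-accretive operator in $L_p$, which we still call $A$. The Yosida approximation $A_\ep=\ep^{-1}(I-J_\ep)$ is $2/\ep$-Lipschitz, and the following facts are standard (see \cite{Ba}): $A_\ep y\in AJ_\ep y$, $\|A_\ep y\|_p\le\|g\|_p$ for $g\in Ay$, and
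\begin{equation}\label{yosida}
\|J_\ep y-J_\delta y\|_p\le(\ep-\delta)\|A_\ep y\|_p,\qquad \|A_\ep y\|_p\le\|A_\delta y\|_p,\qquad 0<\delta<\ep .
\end{equation}

\begin{definition}
Let $T<\infty$, $u_0\in L_p$ and $f\in\bL_{q,p}(T)$. We say that $u$ is an \emph{$\bL_{q,p}$-solution} of \eqref{main} if $u=u_0+I^\alpha z$ with $z\in\bL_{q,p}(T)$ and $f(t)-z(t)\in Au(t)$ for almost all $t$. We then write $Au$ for the selection $f-z$.
\end{definition}

The Besov norm of the initial data in \cite{KPR} is replaced by
$$
[u_0]_{q,p}=\Big(\int_0^T\|A_{t^\alpha}u_0\|_p^q\,dt\Big)^{1/q}.
$$

\begin{theorem}\label{thm1}
Suppose that Assumption \ref{ass} holds, $1<q<\infty$, and
\begin{equation}\label{range}
\alpha=1,\ \ 1<p<\infty,\qquad\text{or}\qquad 0<\alpha<1,\ \ 1<p\le2 .
\end{equation}

(i) Let $f\in\bL_{q,p}(T)$. Assume either that $u_0=0$, or that $\alpha q>1$, $u_0\in L_p$ and $[u_0]_{q,p}<\infty$. Then \eqref{main} has a unique $\bL_{q,p}$-solution, and
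\begin{equation}\label{est}
\|\partial_t^\alpha u\|_{\bL_{q,p}(T)}+\|Au\|_{\bL_{q,p}(T)}\le N(\alpha,p,q)\big(\|f\|_{\bL_{q,p}(T)}+[u_0]_{q,p}\big).
\end{equation}

(ii) Conversely, for every $\bL_{q,p}$-solution, $[u_0]_{q,p}$ is at most $N$ times the left-hand side of \eqref{est}.

(iii) If $u_0=0$ and $f\in\bL_{2,2}(T)$, then the $\bL_{2,2}$-solution satisfies
$$
\big|\{(t,x):|\partial_t^\alpha u|+|Au|>\lambda\}\big|\le\frac{N(\alpha)}\lambda\int_0^T\!\!\int_\Omega|f|\,d\mu\,dt,\qquad\lambda>0 .
$$
\end{theorem}

\begin{theorem}\label{thm2}
Let $0<\alpha<1$ and $(3-\alpha)/(1-\alpha)<p<\infty$. There exist a countable measure space, a subdifferential $A$ satisfying Assumption \ref{ass}, and $f\in\bL_{p,p}(1)$ such that \eqref{main} with $u_0=0$ and $T=1$ has no $\bL_{p,p}$-solution.
\end{theorem}

\begin{remark}
(i) If $u_0=0$ and $f\in\bL_{2,2}(T)\cap\bL_{q,p}(T)$, then the solutions in the two classes coincide, because they are limits of the same approximations in Section 5. Hence \eqref{est} is an estimate for the usual energy solution.

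(ii) If $\alpha q<1$, then every $u_0\in L_p$ is admissible. Indeed, $u_0=I^\alpha\big(t^{-\alpha}u_0/\Gamma(1-\alpha)\big)$, so the initial value can be absorbed into $f$.

(iii) For linear self-adjoint $A$ and $u_0=0$, duality removes the restriction $p\le2$. This recovers \eqref{MR} for $\phi(-\Delta)$ without a scaling condition, as is known from the abstract linear theory.
\end{remark}

\section{Estimates for the discrete equation}

Define $c_k\ge0$ and $a_k>0$ by
$$
(1-s)^\alpha=1-\sum_{k\ge1}c_ks^k,\qquad(1-s)^{-\alpha}=\sum_{k\ge0}a_ks^k .
$$
Then $\sum c_k=1$. For sequences we put
$$
Ku_n=\sum_{k\ge1}c_ku_{n-k},\qquad Du=u-Ku .
$$
On sequences vanishing for $n\le0$, the inverse of $D$ is convolution with $(a_k)$. If $\alpha=1$, then $Du_n=u_n-u_{n-1}$. If $\alpha<1$, then
\begin{equation}\label{kernel}
\begin{gathered}
c_k\sim k^{-1-\alpha},\qquad c_k-c_{k+1}=\frac{1+\alpha}{k+1}\,c_k,\\
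d_k:=\sum_{j\ge k}c_j\sim k^{-\alpha},\qquad a_k\sim(k+1)^{\alpha-1}.
\end{gathered}
\end{equation}

Let $\cA$ be the class of operators $A=b(I-J)$, where $b>0$ and $J$ is a complete contraction with $J0=0$. If $\alpha=1$, we also require that $A$ be the gradient of a convex $C^1$ function $\varphi\ge0$ on $L_2$ with $\varphi(0)=0$. Under Assumption \ref{ass}, every positive multiple of $A_\ep$ belongs to $\cA$. Put $\cD=L_1\cap L_\infty$. The class $\cA$ is invariant under the reflection $A\mapsto-A(-\,\cdot)$ and the translations $A\mapsto A(y+\cdot)-Ay$, $y\in\cD$.

In Sections 3 and 4 we take $A\in\cA$ and study
\begin{equation}\label{disc}
Du_n+Au_n=f_n,\quad 1\le n\le M\,;\qquad u_n=0,\quad n\le0 .
\end{equation}
With $f_n=0$ for $n\le0$, the equation holds for all $n\le M$. It can be written as $(1+b)u_n=bJu_n+Ku_n+f_n$, so it is uniquely solvable in $\cD$ and in $L_p$ by the contraction principle. We write $\|f\|_{q,p}^q=\sum_n\|f_n\|_p^q$.

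If $u,v$ are the solutions with data $f,\hat f$ and $w=u-v$, then nonexpansiveness of $J$ gives
\begin{equation}\label{comp}
\|w_n\|_p\le\|Kw_n\|_p+\|f_n-\hat f_n\|_p,\qquad\text{hence}\qquad
\|w_n\|_p\le\sum_{k=1}^na_{n-k}\|f_k-\hat f_k\|_p .
\end{equation}

We say that $E(p,q)$ holds if $\|Au\|_{q,p}\le N\|f\|_{q,p}$ for all $A\in\cA$, $M$ and $f$. By continuity it is enough to check this for $f_n\in\cD$. By translation and continuity, $E(p,q)$ implies
\begin{equation}\label{transl}
\|Au-Ay\|_{q,p}\le N\|f-Ay\|_{q,p}
\end{equation}
whenever $Du_n+Au_n=f_n$ for $1\le n\le M$ and $u_n=y\in L_p$ for $n\le0$.

\begin{lemma}\label{L2}
$E(2,2)$ holds. If $\alpha=1$, then $\|Du\|_{2,2}\le\|f\|_{2,2}$.
\end{lemma}

\begin{proof}
If $\alpha=1$, convexity gives $\sum_n\langle Au_n,Du_n\rangle\ge\varphi(u_M)\ge0$, and both claims follow.

Let $\alpha<1$. Extend $f$ by zero and solve $Du+(A+\delta)u=f$ for all $n\ge1$, where $\delta>0$. Since $(1+\delta)\|u_n\|_2\le\|Ku_n\|_2+\|f_n\|_2$, we have $u\in\ell_2(\bZ;L_2)$. Let $S=(D+D^*)/2$. For the monotone operator $B=A+\delta$,
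$$
\sum_{n\in\bZ}\langle Bu_n,Su_n\rangle=\frac12\sum_{k\ge1}c_k\sum_{n\in\bZ}\langle Bu_n-Bu_{n-k},u_n-u_{n-k}\rangle\ge0 .
$$
The symbol of $D$ is $(1-e^{-i\xi})^\alpha$. Its argument is at most $\alpha\pi/2$ in absolute value, and its real part is the symbol of $S$. By Plancherel's theorem,
$$
\|Su\|_{2,2}^2=\sum_n\langle Du_n,Su_n\rangle\le\sum_n\langle f_n,Su_n\rangle,\qquad
\cos(\alpha\pi/2)\|Du\|_{2,2}\le\|Su\|_{2,2}.
$$
Thus $\|Du\|_{2,2}\le N\|f\|_{2,2}$. Now restrict to $n\le M$ and let $\delta\to0$.
\end{proof}

The next lemma will be used in two settings.
\begin{enumerate}
\item[(a)] $\Sigma=\{1,\dots,M\}\times\Omega$, $|\cdot|$ is the absolute value, and the data lie in $\cD$.
\item[(b)] $\Sigma=\{1,\dots,M\}$, $|\cdot|$ is the norm of $L_p$, and the data lie in $L_p$.
\end{enumerate}
In both of them,
\begin{equation}\label{L1}
\int_\Sigma|Kw|\le\int_\Sigma|w|,\qquad\int_\Sigma|Ju-Jv|\le\int_\Sigma|u-v| .
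\end{equation}

\begin{lemma}\label{decomp}
Let $u$ solve \eqref{disc} with $f=f^1+f^2$, and let $\lambda>0$. There exists $\nu$ such that $|\nu|\le\lambda$, $\int_\Sigma|\nu|\le\int_\Sigma|f^2|$, and the solution $v$ with data $f^1+\nu$ satisfies
\begin{equation}\label{dec}
\lambda|Z|+\int_{\Sigma\setminus Z}|Au-Av|\le\int_\Sigma|f^2|,\qquad Z:=\{u\ne v\}\subset\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta(y)=(1-\lambda/|y|)_+\,y$. This map is nonexpansive in any normed space. Indeed, let $|y|\ge|y'|$. If $|y'|\le\lambda$, the claim is clear. Otherwise put $s=1-\lambda/|y|$ and $s'=1-\lambda/|y'|$. Then
$$
|\theta(y)-\theta(y')|\le s'|y-y'|+(s-s')|y|,\qquad(s-s')|y|=(1-s')(|y|-|y'|).
$$
Therefore the contraction principle defines $w_1,\dots,w_M$ successively by
$$
(1+b)w_n=\theta(y_n),\qquad y_n=Kw_n+b\big(Ju_n-J(u_n-w_n)\big)+f_n^2,
$$
with $w_n=0$ for $n\le0$. Put $v=u-w$ and $\nu=y-\theta(y)$. Then $Dw+Au-Av=f^2-\nu$, so $v$ is the solution with data $f^1+\nu$. Moreover $|\nu|\le\lambda$, with equality on $Z$, and
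$$
(1+b)|w|+|\nu|=|y|\le|Kw|+b|Ju-Jv|+|f^2| .
$$
Integrating over $\Sigma$ and using \eqref{L1} gives the bound for $\int|\nu|$. Integrating only over $Z$ gives
$$
(1+b)\int_\Sigma|w|+\lambda|Z|\le(1+b)\int_\Sigma|w|-b\int_{\Sigma\setminus Z}|Ju-Jv|+\int_\Sigma|f^2| .
$$
This is \eqref{dec}, because $|Au-Av|=b|Ju-Jv|$ outside $Z$.
\end{proof}

\begin{corollary}\label{down}
(i) In setting (a), for every $\lambda>0$,
\begin{equation}\label{weak}
|\{|Au|>\lambda\}|\le N\lambda^{-2}\int_\Sigma\big(f^2\wedge\lambda|f|\big),
\end{equation}
where $f^2$ now denotes the square of $f$. Consequently $E(p,p)$ holds for $1<p\le2$.

(ii) $E(p,p)$ implies $E(p,q)$ for $1<q<p$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{decomp} to the splitting $f=f1_{|f|\le\lambda}+f1_{|f|>\lambda}$. Take $r=2$ in setting (a) and $r=p$ in setting (b). By Lemma \ref{L2} or by $E(p,p)$,
$$
\int_\Sigma|Av|^r\le N\int_{|f|\le\lambda}|f|^r+N\lambda^{r-1}\int_{|f|>\lambda}|f| .
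$$
With \eqref{dec} and Chebyshev's inequality this yields
$$
|\{|Au|>\lambda\}|\le N\lambda^{-r}\int_{|f|\le\lambda}|f|^r+N\lambda^{-1}\int_{|f|>\lambda}|f| .
$$
In setting (a) this is \eqref{weak}. To finish, multiply by $\lambda^{s-1}$ with $1<s<r$ and integrate.
\end{proof}

\section{Key estimates: rising sun, BMO and $L_q(L_p)$-estimates}

The goal of this section is the discrete form of Theorem \ref{thm1}.

\begin{theorem}\label{key}
$E(p,q)$ holds for all $1<q<\infty$ and all $\alpha,p$ satisfying \eqref{range}.
\end{theorem}

\subsection{The case $\alpha=1$}
We write $z_n=u_n-u_{n-1}$, and all data lie in $\cD$. We first check that sorting two functions decreases the energy.

\begin{lemma}\label{sort}
If $u,v\in\cD$, $\lambda>0$ and $w=(v-u-\lambda)_+$, then
$$
\varphi(u+w)+\varphi(v-w)\le\varphi(u)+\varphi(v).
$$
\end{lemma}

\begin{proof}
The right-hand side minus the left-hand side equals
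$$
\int_0^1\langle A(v-w+sw)-A(u+sw),w\rangle\,ds .
$$
The difference of the two arguments of $A$ is $(v-u)\wedge\lambda$. It is at most $\lambda$ everywhere and equals $\lambda$ on $\{w>0\}$. By \eqref{order} and $A=b(I-J)$, we have $A(v-w+sw)\ge A(u+sw)$ on $\{w>0\}$.
\end{proof}

Define, pointwise on $\Omega$,
$$
\cM_n=\max_{n\le l\le M}\frac1{l-n+1}\sum_{k=n}^l|z_k|,\qquad\cM_{M+1}=0,\qquad z_n^*=\max(\cM_n,\cM_{n+1}).
$$
By the Hardy--Littlewood maximal theorem, $\|z^*\|_{p,p}\le N\|z\|_{p,p}$. The next lemma is the rigorous form of \eqref{formal}.

\begin{lemma}\label{sun}
Let $u$ solve \eqref{disc} with data $c+f_n$, where $c$ does not depend on $n$. Then for $\lambda>0$ and $0<\ep<1$,
$$
(1-\ep)\sum_{n=1}^M\int_\Omega(z_n-\lambda)_+^2\le M\int_\Omega(c-\lambda)_+^2+\frac1\ep\sum_{n=1}^M\int_{\{z_n^*>\lambda\}}|f_n|^2 .
$$
\end{lemma}

\begin{proof}
Define, backward in time,
$$
w_M=0,\qquad w_{n-1}=(w_n+z_n-\lambda)_+,\qquad\zeta_n=w_{n-1}-w_n=\max(z_n-\lambda,-w_n).
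$$
These functions are bounded and supported in sets of finite measure. Since
$$
w_{n-1}=\max_{n\le l\le M}\Big(\sum_{k=n}^l(z_k-\lambda)\Big)_+,
$$
we have $\zeta_n=0$ outside $\{z_n^*>\lambda\}$. Lemma \ref{sort}, applied to $u_{n-1}$ and $u_n+w_n$, gives
$$
\varphi(u_{n-1}+w_{n-1})+\varphi(u_n-\zeta_n)\le\varphi(u_{n-1})+\varphi(u_n+w_n).
$$
Sum over $1\le n\le M$ and use $w_M=0$, $\varphi(u_0)=0$ and $\varphi\ge0$. We get $\sum\varphi(u_n-\zeta_n)\le\sum\varphi(u_n)$. By convexity, $\sum\langle Au_n,\zeta_n\rangle\ge0$. Hence the equation gives
\begin{equation}\label{test}
\sum_n\int(z_n-\lambda)\zeta_n\le\sum_n\int(c-\lambda+f_n)\zeta_n .
\end{equation}
At each point either $\zeta_n=z_n-\lambda$ or $z_n-\lambda<\zeta_n\le0$. In both cases
$$
(z_n-\lambda)\zeta_n\ge\zeta_n^2\ge(z_n-\lambda)_+^2 .
$$
Also $\sum_n\zeta_n=w_0\ge0$, so $c-\lambda$ may be replaced by $(c-\lambda)_+$ in \eqref{test}. It remains to use
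$$
2(c-\lambda)_+\zeta_n\le(c-\lambda)_+^2+\zeta_n^2,\qquad
2f_n\zeta_n\le\ep\zeta_n^2+\ep^{-1}|f_n|^21_{\{z_n^*>\lambda\}} .\qedhere
$$
\end{proof}

For $p<2$ we need an estimate of the high frequencies. For an integer $1\le h\le M$ put
$$
Pz_n=\frac1h\sum_{k=1}^hz_{n+k}=\frac{u_{n+h}-u_n}h,\qquad Q=I-P .
$$

\begin{lemma}\label{high}
Let $u$ solve \eqref{disc} for all $n\ge1$ with data $F_n=(c+f_n)1_{1\le n\le2M}$. Then
$$
\sum_{n\in\bZ}\|Qz_n\|_2^2\le N\sqrt{hM}\,\|c\|_2^2+N\sum_{n=1}^{2M}\|f_n\|_2^2 .
$$
\end{lemma}

\begin{proof}
All sums and norms are taken over $n\in\bZ$, with $f_n=0$ outside $[1,2M]$. By Lemma \ref{L2}, $\|z\|_{2,2}\le\|F\|_{2,2}$. For $n>2M$,
$$
\varphi(u_n)-\varphi(u_{n-1})\le\langle Au_n,z_n\rangle=-\|z_n\|_2^2\le0 .
$$
Since $Qz_n=(u_n-u_{n-1})+h^{-1}(u_n-u_{n+h})$, convexity gives, for $l\ge2M$,
$$
\sum_{n\le l}\langle Au_n,Qz_n\rangle\ge\varphi(u_l)-\frac1h\sum_{k=1}^h\varphi(u_{l+k})\ge0 .
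$$
As $P$ is a contraction on $\ell_2(\bZ;L_2)$, it follows that
$$
\frac12\|Qz\|_{2,2}^2\le\sum_n\langle z_n,Qz_n\rangle\le\sum_n\langle F_n,Qz_n\rangle .
$$
The sequence $Q^*1_{[1,2M]}$ is bounded by $1$ and has at most $2h$ nonzero terms. So the last sum is at most
$$
\|f\|_{2,2}\|Qz\|_{2,2}+\sqrt{2h}\,\|c\|_2\big(\sqrt{2M}\,\|c\|_2+\|f\|_{2,2}\big).
$$
Young's inequality and $h\le M$ finish the proof.
\end{proof}

\begin{lemma}\label{RH}
Let $1<p<\infty$ and $\ep>0$. If $u$ solves \eqref{disc} with data $c+f_n$, then
$$
\|z\|_{p,p}\le(1+\ep)M^{1/p}\|c\|_p+N(p,\ep)\|f\|_{p,p}.
$$
\end{lemma}

\begin{proof}
The case $p=2$ is contained in Lemma \ref{L2}.

\textbf{Step 1} ($p>2$). Multiply the inequality of Lemma \ref{sun} by $\lambda^{p-3}$ and integrate over $\lambda>0$. Note that $\int_0^\infty(s-\lambda)_+^2\lambda^{p-3}d\lambda$ is a constant multiple of $s_+^p$. Do the same for $-u$, which solves the reflected equation, and add. By H\"older's inequality and the maximal theorem,
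$$
(1-\ep)\|z\|_{p,p}^p\le M\|c\|_p^p+N\ep^{-1}\|f\|_{p,p}^2\|z\|_{p,p}^{p-2}.
$$
The claim follows from Young's inequality after renaming $\ep$.

\textbf{Step 2} ($p<2$). Put $f_n=0$ for $n>M$ and continue $u$ as in Lemma \ref{high}. Let $u^0$ be the solution corresponding to $f=0$. Here $a_k=1$, so \eqref{comp} gives $\|u_n-u_n^0\|_p\le M^{1/p'}\|f\|_{p,p}$. Comparing $u^0$ with its shift by one step gives $\|u_n^0-u_{n-1}^0\|_p\le\|c\|_p$ for $n\le2M$. Hence, with norms taken over $1\le n\le M$,
\begin{equation}\label{low}
\begin{gathered}
\|Pz\|_{p,p}\le M^{1/p}\|c\|_p+2(M/h)\|f\|_{p,p},\\
\|z\|_{p,p}\le M^{1/p}\|c\|_p+2M\|f\|_{p,p}.
\end{gathered}
\end{equation}

Fix $R\ge1$. For $\lambda>0$, apply Lemma \ref{decomp} in setting (a), with $2M$ in place of $M$, to
$$
F^1=c1_{|c|\le R\lambda}+f1_{|f|\le\lambda},\qquad F^2=c1_{|c|>R\lambda}+f1_{|f|>\lambda}.
$$
For $1\le n\le M$, we have $Qz=QDv$ at $(n,x)$ unless one of $(n-1,x)$, $(n,x)$, $(n+h,x)$ lies in $Z$. Apply Lemma \ref{high} to $v$, whose data have the constant part $c1_{|c|\le R\lambda}$. Since $\int|\nu|^2\le\lambda\int|F^2|$, we obtain
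\begin{multline*}
|\{(n,x):1\le n\le M,\ |Qz_n(x)|>\lambda\}|\\
\le\frac N\lambda\int|F^2|+\frac N{\lambda^2}\Big(\sqrt{hM}\,\|c1_{|c|\le R\lambda}\|_2^2+\int_{|f|\le\lambda}|f|^2\Big).
\end{multline*}
Multiplying by $\lambda^{p-1}$ and integrating,
$$
\|Qz\|_{p,p}^p\le N\Big(R^{1-p}+R^{2-p}\sqrt{h/M}\Big)M\|c\|_p^p+N\|f\|_{p,p}^p .
$$
Choose first $R$ and then $\kappa\in(0,1)$ so that $N(R^{1-p}+R^{2-p}\sqrt\kappa)\le\ep^p$. If $\kappa M\ge1$, take $h=\lfloor\kappa M\rfloor$ and add the first inequality in \eqref{low}. If $\kappa M<1$, use the second one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key} for $\alpha=1$]
Lemma \ref{RH} with $c=0$ gives $E(p,p)$, and Corollary \ref{down} gives $E(p,q)$ for $q<p$.

Let $s=q/p>1$, $G_n=\|Au_n\|_p^p$ and $H_n=\|f_n\|_p^p$. On an interval of integers $I=(n_0,n_1]\subset[1,M]$, the sequence $u_n-u_{n_0}$ solves the equation with the operator translated by $u_{n_0}$ and with data $-Au_{n_0}+f_n$. Since $Au=f-z$, Lemma \ref{RH} gives, for any $\ep>0$,
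$$
\sum_IG_n\le(1+\ep)|I|G_{n_0}+N(p,\ep)\sum_IH_n .
$$
If $I$ is a maximal interval in $\{G>\lambda\}$, then $G_{n_0}\le\lambda$; note that $G_0=0$. Summing over these intervals,
$$
\sum_{G>\lambda}G_n\le(1+\ep)\lambda\,|\{G>\lambda\}|+N(p,\ep)\sum_{G>\lambda}H_n .
$$
Multiply by $(s-1)\lambda^{s-2}$ and integrate to get
$$
\sum_nG_n^s\le(1+\ep)\frac{s-1}s\sum_nG_n^s+N(p,\ep)\sum_nH_nG_n^{s-1}.
$$
Taking $\ep<1/(s-1)$ and using H\"older's inequality, we obtain $E(p,q)$.
\end{proof}

\subsection{The case $\alpha<1$}
Fix $p\in(1,2]$ and write $\|\cdot\|=\|\cdot\|_p$. The data lie in $L_p$.

\begin{lemma}\label{holder}
If $u$ solves \eqref{disc} and $\|f_n\|\le B$ for all $n$, then
$$
\|u_n-u_{n-h}\|\le NBh^\alpha,\qquad n\le M,\ h\ge1 .
$$
\end{lemma}

\begin{proof}
Let $H$ be the maximum of $h^{-\alpha}\|u_n-u_{n-h}\|$, and let it be attained at $(n,h)$. Put $y_l=u_l-u_{l-h}$. By \eqref{comp}, applied to $u$ and its shift,
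$$
Hh^\alpha=\|y_n\|\le\|Ky_n\|+2B .
$$
Write
$$
Ky_n=c_{2h}\sum_{k=1}^{2h}y_{n-k}+\sum_{k\ge1}(c_k-c_{2h}1_{k\le2h})\,y_{n-k}.
$$
The coefficients in the second sum are nonnegative and add up to $1-2hc_{2h}$. The first sum telescopes to $\sum_{k=1}^h(u_{n-k}-u_{n-k-2h})$, whose norm is at most $hH(2h)^\alpha$. Therefore
$$
\|Ky_n\|\le Hh^\alpha\big(1-(2-2^\alpha)hc_{2h}\big).
$$
Thus $(2-2^\alpha)h^{1+\alpha}c_{2h}H\le2B$, and \eqref{kernel} gives the claim.
\end{proof}

\begin{lemma}\label{BMO}
Under the assumptions of Lemma \ref{holder}, for every interval of integers $I=(n_0,n_0+r]\subset(-\infty,M]$ there exists $y\in L_p$ such that
$$
\sum_{n\in I}\|Au_n-Ay\|\le NBr .
$$
\end{lemma}

\begin{proof}
For $k\ge1$ put $m_k=\sum_{i\ge0}c_{k+i}(u_{n_0}-u_{n_0-i})$. By Lemma \ref{holder} and \eqref{kernel},
$$
\|m_k-m_{k+1}\|\le NB\sum_{i\ge0}(k+i)^{-2-\alpha}i^\alpha\le NB/k .
$$
Hence $\|m_k-m_r\|\le NB(1+\log(r/k))\le NB(r/k)^\alpha$ for $k\le r$. By the contraction principle there is $y\in L_p$ such that
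$$
Ay+m_r=d_re,\qquad e:=u_{n_0}-y .
$$
Let $\tilde u_k=u_{n_0+k}-y$ for $k\ge1$ and $\tilde u_k=0$ for $k\le0$. Then $Du_{n_0+k}=D\tilde u_k-d_ke+m_k$, and so for $1\le k\le r$,
\begin{equation}\label{local}
D\tilde u_k+A(y+\tilde u_k)-Ay=\tilde f_k:=f_{n_0+k}+(m_r-m_k)+(d_k-d_r)e .
\end{equation}

We claim that $\|e\|\le NBr^\alpha$. The sequence $(d_k)_{k\ge1}$ is $D$ applied to $1_{k\ge1}$, so $\sum_{k=1}^ra_{r-k}d_k=1$. Also $k^{-\alpha}\le Nd_k$ and $d_k\ge d_r$ for $k\le r$. Thus \eqref{comp}, applied to \eqref{local}, gives
$$
\|\tilde u_r\|\le NBr^\alpha+\Big(1-d_r\sum_{j=0}^{r-1}a_j\Big)\|e\| .
$$
On the other hand, $\|\tilde u_r\|\ge\|e\|-NBr^\alpha$ by Lemma \ref{holder}. Since $d_r\sum_{j<r}a_j\sim1$, the claim follows.

Consequently $\|\tilde f_k\|\le NB(r/k)^\alpha$. Fix $q_0$ with $1<q_0<p\wedge\alpha^{-1}$. By Corollary \ref{down}, $E(p,q_0)$ holds. Applying \eqref{transl} to \eqref{local},
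$$
\sum_{n\in I}\|Au_n-Ay\|^{q_0}\le NB^{q_0}\sum_{k=1}^r(r/k)^{\alpha q_0}\le NB^{q_0}r .
$$
H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key} for $\alpha<1$]
For $\lambda>0$, apply Lemma \ref{decomp} in setting (b) with $f^1=f1_{\|f\|\le\lambda}$. Put $G_n=\|Au_n\|$ and $V_n=\|Av_n\|$. Then $G=V$ outside $Z$, and
$$
|Z|\le\lambda^{-1}\sum_{\|f_n\|>\lambda}\|f_n\| .
$$
The data of $v$ are bounded by $2\lambda$. By Lemma \ref{BMO}, for every interval $I\subset(-\infty,M]$ there is a number $\xi_I$ with $\sum_I|V-\xi_I|\le N_0\lambda|I|$.

Let $R\ge4N_0$. Consider the dyadic intervals $(M-(i+1)2^l,M-i2^l]$, $i,l\ge0$. The set $\{V>R\lambda\}$ is covered by the maximal ones in which its density exceeds $1/4$. In each such interval $I$ the density is at most $1/2$, so $\xi_I\le(R+2N_0)\lambda$. Hence $|\{V>2R\lambda\}\cap I|\le2N_0|I|/R$. Summing over $I$,
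$$
|\{V>2R\lambda\}|\le\frac{8N_0}R|\{V>R\lambda\}| .
$$
It follows that
$$
|\{G>2R\lambda\}|\le3|Z|+\frac{8N_0}R|\{G>R\lambda\}| .
$$
Multiply by $q\lambda^{q-1}$ and integrate:
$$
(2R)^{-q}\sum_nG_n^q\le3q'\|f\|_{q,p}^q+8N_0R^{-q-1}\sum_nG_n^q .
$$
Taking $R=2^{q+4}N_0$ gives $E(p,q)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

For $w$ vanishing on $(-\infty,0)$ and $\tau>0$, put
$$
D_\tau w(t)=\tau^{-\alpha}\Big(w(t)-\sum_{k\ge1}c_kw(t-k\tau)\Big).
$$
The operator $D_\tau I^\alpha$ is convolution with $\tau^{-1}\rho(\cdot/\tau)$, where $\rho=D_1(t_+^{\alpha-1}/\Gamma(\alpha))$. The function $\rho$ is integrable on $(0,\infty)$ and has integral one (see \cite[\S20.1]{SKM}). Therefore
\begin{equation}\label{GL}
D_\tau I^\alpha z\to z\quad\text{in }\bL_{q,p}(T)\quad\text{as }\tau\to0 .
\end{equation}

\textbf{Step 1} (Uniqueness). This step is valid for all $\alpha\in(0,1]$ and $p,q\in(1,\infty)$. Let $\cX$ be $\bL_{q,p}(T)$ with the equivalent norm $\|e^{-t}w\|_{\bL_{q,p}(T)}$. Its dual is uniformly convex, so the normalized duality map $j$ is single-valued and uniformly continuous on bounded sets \cite{Ba}. The right shift by $s$ has norm at most $e^{-s}$ on $\cX$. Hence
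$$
\langle D_\tau w,jw\rangle\ge\tau^{-\alpha}(1-e^{-\tau})^\alpha\|w\|_\cX^2,
$$
and by \eqref{GL},
\begin{equation}\label{accr}
\langle z,j(I^\alpha z)\rangle\ge\|I^\alpha z\|_\cX^2 .
\end{equation}
The operator $A$, acting pointwise in $t$, is $m$-accretive in $\cX$. If $w$ is the difference of two solutions, then $\langle\partial_t^\alpha w,jw\rangle\le0$, so $w=0$ by \eqref{accr}.

\textbf{Step 2} (Existence for $u_0$ in the domain of $A$). Let $g_0\in Au_0$; this includes the case $u_0=g_0=0$. Put $y=u_0+\ep g_0$, so that $A_\ep y=g_0$. Since $A_\ep$ is Lipschitz, Picard iteration gives $z_\ep\in\cX$ such that
$$
u_\ep=y+I^\alpha z_\ep,\qquad z_\ep+g_\ep=f,\qquad g_\ep:=A_\ep u_\ep .
$$
By \eqref{GL}, $f_\tau:=D_\tau(u_\ep-y)+g_\ep$ tends to $f$ as $\tau\to0$. For almost every $t\in(0,\tau)$, the sequence $u_\ep(t+(n-1)\tau)$, extended by $y$ for $n\le0$, solves the discrete equation with the operator $\tau^\alpha A_\ep\in\cA$ and data $\tau^\alpha f_\tau(t+(n-1)\tau)$. Apply \eqref{transl}, which holds by Theorem \ref{key}. Raise it to the power $q$, integrate over $t\in(0,\tau)$ and let $\tau\to0$. This gives
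\begin{equation}\label{unif}
\|g_\ep-g_0\|_{\bL_{q,p}(T)}\le N\|f-g_0\|_{\bL_{q,p}(T)} .
\end{equation}

Let $w=I^\alpha(z_\ep-z_\delta)$ and $\tilde w=J_\ep u_\ep-J_\delta u_\delta$. By \eqref{unif}, $w$ is bounded in $\cX$ and $\|w-\tilde w\|_\cX=O(\ep+\delta)$. Since $g_\ep\in AJ_\ep u_\ep$, accretivity and \eqref{accr} give
$$
\|w\|_\cX^2\le-\langle g_\ep-g_\delta,jw\rangle\le\langle g_\ep-g_\delta,j\tilde w-jw\rangle\to0\quad\text{as }\ep,\delta\to0 .
$$
Thus $u_\ep$ and $J_\ep u_\ep$ converge in $\cX$ to some $u$. Along a subsequence $g_\ep\to g$ weakly, and $u=u_0+I^\alpha(f-g)$. Choose $\bar g\in A\bar u$ with $\bar u+\bar g=u+g$. Passing to the limit in $\langle g_\ep-\bar g,j(J_\ep u_\ep-\bar u)\rangle\ge0$, we get $u=\bar u$ and $g=\bar g$. So $u$ is a solution, and by \eqref{unif},
\begin{equation}\label{domain}
\|\partial_t^\alpha u\|_{\bL_{q,p}(T)}+\|Au\|_{\bL_{q,p}(T)}\le N\big(\|f\|_{\bL_{q,p}(T)}+T^{1/q}\|g_0\|_p\big).
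\end{equation}

\textbf{Step 3} (General initial data). Let $\alpha q>1$. For $0<s\le T$ put $y(s)=J_{s^\alpha}u_0$ and $a(s)=\|A_{s^\alpha}u_0\|_p$, and let $a(s)=0$ for $s>T$. By \eqref{yosida}, $s^{1/q}a(s)\le[u_0]_{q,p}$, so $y(0+)=u_0$. Also by \eqref{yosida}, $y$ is locally Lipschitz and $\|y'(s)\|_p\le s^{\alpha-1}a(s)$, which is integrable by H\"older's inequality.

Define $U(t)=y(-t)$ on $[-T,0)$ and $U(t)=u_0$ on $[0,T]$. With fractional integrals starting at $-T$, we have $U=y(T)+I^\alpha\zeta$, where $\zeta=I^{1-\alpha}U'$. If $\alpha=1$, then $\zeta=U'$. If $\alpha<1$, then for $t>0$,
\begin{gather*}
\|\zeta(-t)\|_p\le N\int_1^\infty(\sigma-1)^{-\alpha}\sigma^{\alpha-1}a(t\sigma)\,d\sigma,\\
\|\zeta(t)\|_p\le N\int_0^\infty(\sigma+1)^{-\alpha}\sigma^{\alpha-1}a(t\sigma)\,d\sigma .
\end{gather*}
By Minkowski's inequality and $\alpha q>1$, in all cases $\|\zeta\|_{L_q((-T,T);L_p)}\le N[u_0]_{q,p}$.

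Let $F=\zeta+A_{|t|^\alpha}u_0$ on $(-T,0)$ and $F=\zeta+f$ on $(0,T)$. Apply Step 2 on $(-T,T)$ with data $F$, initial value $y(T)$ and $g_0=A_{T^\alpha}u_0$. Write the solution as $u=y(T)+I^\alpha\tilde z$. By uniqueness, $u=U$ and $\tilde z=\zeta$ on $(-T,0)$. Hence on $(0,T)$ the function $u$ solves \eqref{main} with $\partial_t^\alpha u=\tilde z-\zeta$. Now \eqref{est} follows from \eqref{domain}. This proves (i).

\textbf{Step 4} (Assertions (ii) and (iii)). For any solution, with $z=\partial_t^\alpha u$,
$$
\|A_{t^\alpha}u_0\|_p\le\|Au(t)\|_p+2t^{-\alpha}\|u(t)-u_0\|_p
\le\|Au(t)\|_p+N\int_0^1(1-\sigma)^{\alpha-1}\|z(t\sigma)\|_p\,d\sigma .
$$
Minkowski's inequality gives (ii).

For (iii), note that \eqref{weak} extends by approximation to data in $L_2$. Let $g=Au$ and $\hat u=u+\ep g$, so that $A_\ep\hat u=g$. Then
$$
D_\tau\hat u+A_\ep\hat u=\hat f:=D_\tau u+\ep D_\tau g+g .
$$
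As in Step 2, \eqref{weak} gives $|\{|g|>\lambda\}|\le N\lambda^{-2}\iint(|\hat f|^2\wedge\lambda|\hat f|)$. Let $\ep\to0$ and then $\tau\to0$. By \eqref{GL}, $\hat f\to f$ in $\bL_{2,2}(T)$, so the same inequality holds with $f$. This implies (iii). The theorem is proved. \qed

\section{Proof of Theorem \ref{thm2}}

We build a function $Z=\partial_t^\alpha v_0$ of size $\sqrt n$ from $n$ separated time scales. We then construct a graph that carries the flux $-Z$ away from one vertex at a cost of order $n^{3/2+\alpha/(1-\alpha)}$. The mechanism is that a saturating edge can transmit an arbitrary bounded flux while the difference across it stays constant.

Fix a large integer $n$ and $\ep\in(0,1/2)$. In this section $N$ is independent of $n$ and $\ep$. Functions of $t$ are defined on $[0,1]$ and extended by zero to $t<0$. For Lipschitz $v$ with $v(0)=0$ we use
\begin{equation}\label{marchaud}
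\partial_t^\alpha v(t)=\frac\alpha{\Gamma(1-\alpha)}\int_0^\infty\frac{v(t)-v(t-r)}{r^{1+\alpha}}\,dr .
\end{equation}

\textbf{Step 1} (Staircases). Let $\delta=\ep/(3n)$, and let $k$ be the least even integer with $k\ge8$ and $k\ge\delta^{-\alpha/(1-\alpha)}$. Let $S$ be the continuous function that equals $i/k$ on $[i/k,(i+1-\delta)/k]$, $i\ge0$, and is affine in between. Then
$$
|S(r)-S(r')|\le\omega(|r-r'|)\quad\text{on }[0,1/2],\qquad\omega(r):=\min(r/\delta,\,r+1/k,\,1),
$$
and
\begin{equation}\label{omega}
\int_0^\infty\omega(r)r^{-1-\alpha}\,dr\le N(1+k^{\alpha-1}\delta^{-\alpha})\le N .
\end{equation}

Put $G_0=(0,1)$ and $\rho_0=1$. Suppose that $G_{j-1}$ is a finite union of open intervals. Choose $0<\rho_j\le\rho_{j-1}/2$ so that $C_j=\{t:\dist(t,G_{j-1}^c)\ge\rho_j\}$ satisfies $|G_{j-1}\setminus C_j|\le\delta$. Let $E_j$ be the union of the cells $[lh,(l+1)h]$, $l\in\bZ$, contained in $C_j$. Here $h=h_j$ is so small that $|C_j\setminus E_j|\le\delta$ and $h^\alpha\le\rho_j$; a further condition on $h$ is imposed below. Define
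\begin{gather*}
\eta_j(t)=h^\alpha S\big(\dist(t/h,\bZ)\big)1_{E_j}(t),\qquad z_j=\partial_t^\alpha\eta_j,\\
P_{ji}=\{t\in E_j:i/k<\dist(t/h,\bZ)<(i+1-\delta)/k\},\qquad G_j=\bigcup_{0\le i<k/2}P_{ji}.
\end{gather*}
The function $\eta_j$ equals the constant $\ell_{ji}=h^\alpha i/k$ on $P_{ji}$. The sets $G_j$ decrease, and $|G_n|\ge1-\ep$. By \eqref{marchaud} and \eqref{omega},
\begin{equation}\label{bdd}
|z_j|+|\partial_t^\alpha(\eta_j\wedge\ell_{ji})|\le N .
\end{equation}

On the last eighth of each cell of $E_j$ we have $|\eta_j(t)-\eta_j(t-h/2)|\ge h^\alpha/8$. On the other hand, $\eta_j=I^\alpha z_j$, so Young's convolution inequality gives
$$
\|\eta_j-\eta_j(\cdot-h/2)\|_{L_2(0,1)}\le Nh^\alpha\|z_j\|_{L_2(0,1)} .
$$
Since $|E_j|\ge1/2$, we get $\|z_j\|_{L_2(0,1)}\ge1/N$.

As $h\to0$, $z_j$ tends to zero weakly, because it is bounded and $\int_0^tz_j=I^{1-\alpha}\eta_j(t)\to0$. Let $Z_j=z_1+\dots+z_j$. Recall that $\|X+Y\|_r^2\le\|X\|_r^2+2\langle Y,X^*\rangle+(r-1)\|Y\|_r^2$ in $L_r$ for $r\ge2$, where $X^*$ is the image of $X$ under the normalized duality map. Hence we can take $h_j$ so small that
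$$
\|Z_j\|_{L_2}^2\ge\|Z_{j-1}\|_{L_2}^2+1/N,\qquad\|Z_j\|_{L_{2p}}^2\le\|Z_{j-1}\|_{L_{2p}}^2+N .
$$
For $Z=Z_n$ this gives
\begin{equation}\label{Z}
\|Z\|_{L_p(0,1)}\sim\|Z\|_{L_{2p}(0,1)}\sim\sqrt n .
\end{equation}

Put $v_j=\eta_{j+1}+\dots+\eta_n$, so that $\partial_t^\alpha v_0=Z$ and $v_n=0$. For $j<n$, the function $v_j$ is supported in $C_{j+1}$ and $0\le v_j\le\rho_{j+1}$. Thus $0\le v_j\le\dist(\cdot,G_j^c)$ for all $j$. Let $\psi_{ji}=\dist(\cdot,G_j^c)$ on $P_{ji}$ and $\psi_{ji}=-\dist(\cdot,G_j^c)$ elsewhere. This function is $1$-Lipschitz and vanishes at $0$, so $|\partial_t^\alpha\psi_{ji}|\le N$. Moreover,
\begin{equation}\label{sign}
\psi_{ji}\pm v_j\ge0\ \text{ on }P_{ji},\qquad\psi_{ji}\pm v_j\le0\ \text{ outside }P_{ji}.
\end{equation}

\textbf{Step 2} (The graph). Let
$$
\Lambda=\sqrt n/\ep,\qquad\sigma=-\Lambda^{-1}Z\,1_{G_n\cap\{|Z|\le\Lambda\}},
$$
so that $|\sigma|\le1$. Take vertices $x_1,\dots,x_{n+1}$ and set $u(t,x_j)=v_{j-1}(t)$. For each pair $(j,i)$ with $1\le j\le n$ and $0\le i<k/2$, write $P=P_{ji}$, $\ell=\ell_{ji}$, $\psi=\psi_{ji}$. Add four new vertices $y,y^1,y^2,y^3$, at which $u$ equals, respectively,
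$$
\eta_j\wedge\ell+v_j,\qquad\eta_j\wedge\ell+\psi,\qquad\eta_j-\psi,\qquad-\psi .
$$
Add also the following five directed edges $e=(e_-\to e_+)$. Each has a threshold $\ell_e$, a capacity $\kappa_e$ and a flux $\phi_e(t)$, and we put $\Delta_e=u(e_-)-u(e_+)-\ell_e$.
$$
\begin{array}{c|c|c|c|c}
e&\ell_e&\kappa_e&\Delta_e&\phi_e\\ \hline
y\to x_j&0&2\Lambda&-(\eta_j-\ell)_+&\Lambda(1-\sigma)1_P\\
y\to x_{j+1}&\ell&2\Lambda&-(\ell-\eta_j)_+&\Lambda(1+\sigma)1_P\\
y^1\to y&0&2\Lambda&\psi-v_j&2\Lambda1_P\\
x_j\to y^2&0&\Lambda&\psi+v_j&\Lambda1_P\\
x_{j+1}\to y^3&0&\Lambda&\psi+v_j&\Lambda1_P
\end{array}
$$
Let $\Omega$ be the set of all vertices. Give mass $1$ to $x_1$, mass $n^{-p}$ to $x_2,\dots,x_n$ and to the vertices $y$, and mass $\Lambda$ to all the others. Define
$$
\varphi(w)=\sum_e\kappa_e\big(w(e_-)-w(e_+)-\ell_e\big)_+,\qquad A=\partial\varphi\ \text{ in }L_2(\Omega,\mu).
$$
Since $\ell_e\ge0$, we have $\varphi(0)=0$, and \eqref{twopoint} holds as for \eqref{forms}. So $A$ satisfies Assumption \ref{ass}.

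By \eqref{sign} and the identity $\eta_j=\ell$ on $P$, every edge satisfies $0\le\phi_e\le\kappa_e$, with $\phi_e=0$ when $\Delta_e<0$ and $\phi_e=\kappa_e$ when $\Delta_e>0$. Hence $g(t)\in Au(t)$, where $\mu(\{x\})g(t,x)$ is the total flux out of $x$ minus the total flux into $x$.

The five edges of the pair $(j,i)$ contribute the net outflow $\Lambda\sigma1_P$ at $x_j$, $-\Lambda\sigma1_P$ at $x_{j+1}$, and $0$ at $y$. Since $\sigma$ vanishes outside $G_n\subset G_j$, summation over $i$ and $j$ shows that $g(x_1)=\Lambda\sigma$. It also shows that $g=0$ at the vertices of mass $n^{-p}$ and that $|g|\le2$ at the vertices of mass $\Lambda$.

\textbf{Step 3} (Conclusion). The function $u$ solves \eqref{main} with $u_0=0$ and $f:=\partial_t^\alpha u+g$. At $x_1$, the function $f$ equals $Z$ times the indicator of $G_n^c\cup\{|Z|>\Lambda\}$, a subset of $[0,1]$ of measure at most $N\ep$. By \eqref{Z} and H\"older's inequality, its contribution to $\|f\|_{\bL_{p,p}(1)}^p$ is at most $N\sqrt\ep\,n^{p/2}$. By \eqref{bdd}, $|f|\le Nn$ at the vertices of mass $n^{-p}$ and $|f|\le N$ at those of mass $\Lambda$. There are at most $Nnk$ vertices. Therefore
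$$
\|f\|_{\bL_{p,p}(1)}^p\le N\sqrt\ep\,n^{p/2}+N(\ep)\,n^{\frac32+\frac\alpha{1-\alpha}},\qquad
\|\partial_t^\alpha u\|_{\bL_{p,p}(1)}^p\ge n^{p/2}/N .
$$
Our assumption on $p$ means that $p/2>3/2+\alpha/(1-\alpha)$. So the ratio $\|f\|/\|\partial_t^\alpha u\|$ can be made arbitrarily small by choosing first $\ep$ and then $n$.

Multiplying all masses and capacities by one constant changes neither $A$ nor $u$. Hence there are finite examples $(\Omega_l,\varphi_l,u^l,f^l)$, $l\ge1$, with
$$
\|f^l\|_{\bL_{p,p}(1)}\le2^{-l},\qquad\|\partial_t^\alpha u^l\|_{\bL_{p,p}(1)}=1 .
$$
On the disjoint union of the $\Omega_l$, take $\varphi=\sum_l\varphi_l$ and $f=(f^l)$. Then $f\in\bL_{p,p}(1)$, and $\partial\varphi$ acts on each $\Omega_l$ separately. By Step 1 of Section 5, an $\bL_{p,p}$-solution would equal $u^l$ on $\Omega_l$ for every $l$. Its derivative would then have infinite norm, which is impossible. The theorem is proved. \qed

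\begin{thebibliography}{99}

\bibitem{AM} E. Acerbi and G. Mingione, Gradient estimates for a class of parabolic systems, \emph{Duke Math. J.} 136 (2007), 285--320.

\bibitem{Ak} G. Akagi, Fractional flows driven by subdifferentials in Hilbert spaces, \emph{Israel J. Math.} 234 (2019), 809--862.

\bibitem{Ba} V. Barbu, \emph{Nonlinear Differential Equations of Monotone Types in Banach Spaces}, Springer, 2010.

\bibitem{BC} Ph. B\'enilan and M. G. Crandall, Completely accretive operators, in \emph{Semigroup Theory and Evolution Equations}, Lecture Notes in Pure and Appl. Math. 135, Dekker, 1991, 41--75.

\bibitem{Br} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{BS} H. Brezis and W. A. Strauss, Semi-linear second-order elliptic equations in $L^1$, \emph{J. Math. Soc. Japan} 25 (1973), 565--590.

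\bibitem{CO} R. V. Chacon and D. S. Ornstein, A general ergodic theorem, \emph{Illinois J. Math.} 4 (1960), 153--160.

\bibitem{CM} A. Cianchi and V. Maz'ya, Second-order regularity for parabolic $p$-Laplace problems, \emph{J. Geom. Anal.} 30 (2020), 1565--1583.

\bibitem{CG} F. Cipriani and G. Grillo, Nonlinear Markov semigroups, nonlinear Dirichlet forms and applications to minimal surfaces, \emph{J. Reine Angew. Math.} 562 (2003), 201--235.

\bibitem{DK} H. Dong and D. Kim, $L_p$-estimates for time fractional parabolic equations with coefficients measurable in time, \emph{Adv. Math.} 345 (2019), 289--345.

\bibitem{DL} H. Dong and Y. Liu, Sobolev estimates for fractional parabolic equations with space-time non-local operators, \emph{Calc. Var. Partial Differential Equations} 62 (2023).

\bibitem{DR} H. Dong and J. Ryu, $L_p$-estimates for nonlocal equations with general L\'evy measures, arXiv:2512.24704.

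\bibitem{EGH} M. Egert, J. Giesselmann and M. Hoffmann, Quantitative maximal $\mathrm{L}^p$-regularity for generators of real contraction semigroups, arXiv:2610.23357.

\bibitem{Ge} F. W. Gehring, The $L^p$-integrability of the partial derivatives of a quasiconformal mapping, \emph{Acta Math.} 130 (1973), 265--277.

\bibitem{Gr} G. Gripenberg, Volterra integro-differential equations with accretive nonlinearity, \emph{J. Differential Equations} 60 (1985), 57--79.

\bibitem{He} D. He, Holomorphic calculus on $L^p(\ell^q)$ with optimal angle, arXiv:2611.07430.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.

\bibitem{KPR} K.-H. Kim, D. Park and J. Ryu, An $L_q(L_p)$-theory for diffusion equations with space-time nonlocal operators, \emph{J. Differential Equations} 287 (2021), 376--427.

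\bibitem{La} D. Lamberton, \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$, \emph{J. Funct. Anal.} 72 (1987), 252--262.

\bibitem{MK} R. Metzler and J. Klafter, The random walk's guide to anomalous diffusion: a fractional dynamics approach, \emph{Phys. Rep.} 339 (2000), 1--77.

\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026.

\bibitem{SKM} S. G. Samko, A. A. Kilbas and O. I. Marichev, \emph{Fractional Integrals and Derivatives}, Gordon and Breach, 1993.

\bibitem{We} L. Weis, A new approach to maximal $L_p$-regularity, in \emph{Evolution Equations and Their Applications in Physical and Life Sciences}, Lecture Notes in Pure and Appl. Math. 215, Dekker, 2001, 195--214.

\bibitem{Za} R. Zacher, Maximal regularity of type $L_p$ for abstract parabolic Volterra equations, \emph{J. Evol. Equ.} 5 (2005), 79--103.

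\end{thebibliography}

\end{document}
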